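# Propagation of singular vortex filaments in 3D inviscid incompressible fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence and uniqueness for the three-dimensional Euler equations with vorticity that is infinite along a curve. The curve may be any smooth knot or link, the divergence may be as strong as $\log(1/\mathrm{dist})$, and the background vorticity may be any compactly supported Lipschitz field. No symmetry or smallness is assumed. The singular curve moves with the fluid, the profile persists up to stretching and a bounded remainder, and the flow map is bi-Lipschitz although the velocity is not Lipschitz. The solution is unique among all weak solutions obeying the energy inequality, and it is the inviscid limit of Leray solutions.

---

The vorticity $\omega=\operatorname{curl}u$ of an ideal incompressible fluid in $\mathbb R^3$ obeys
$$\partial_t\omega+u\cdot\nabla\omega=\omega\cdot\nabla u,\qquad u=\operatorname{curl}(-\Delta)^{-1}\omega .\tag{1}$$
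In terms of the flow $\phi_t$ of $u$, this is Cauchy's formula $\omega\circ\phi_t=\nabla\phi_t\,\omega_0$. The classical local theory [MB] requires a Lipschitz velocity, and smooth solutions continue as long as the vorticity stays bounded [BKM]. At this threshold the equations are ill-posed [BL, EM]. Below it, weak solutions obeying the energy inequality need not be unique [CZZ].

In the plane there is no stretching, and Yudovich's theorem [Y] allows vorticity diverging about as fast as $\log\log(1/|x|)$. Within that class, Drivas, Elgindi and La [DEL] studied which singular structures survive. To a modulus of continuity $L$ on $(0,\mathsf m_L]$ they associate the profile
$$\mathcal M(r)=\int_r^{\mathsf m_L}\frac{d\varrho}{L(\varrho)}\quad(r\le \mathsf m_L),\qquad \mathcal M(r)=0\quad (r>\mathsf m_L),\tag{2}$$
which is unbounded exactly when $L$ is Osgood. Up to constants,

- $L(r)=r\log(1/r)$ gives $\mathcal M(r)=\log\log(1/r)$,
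- $L(r)=r\log^{1-\beta}(1/r)$, with $0<\beta<1$, gives $\mathcal M(r)=\log^\beta(1/r)$,
- $L(r)=r$ gives $\mathcal M(r)=\log(1/r)$.

They show that $\mathcal M$ is propagated by linear transport with modulus $L$, and that the first profile is propagated by 2D Euler. The other two lie outside Yudovich's class. They suggest that the rotation of a strong radial vortex might nevertheless yield "supercritical" uniqueness, possibly even for a logarithmic vortex.

We prove such a theorem in three dimensions, where there is no Yudovich theory to start from. Here is a special case of Theorems 2 and 3. Let $\Gamma_0$ be a smooth embedded closed curve, $d_0$ the distance to it, and $\tau$ its unit tangent at the nearest point. Take $r_0$ small and
$$\omega_0=\log_+(r_0/d_0)\,\tau+b_0,$$
where $b_0$ is any compactly supported, Lipschitz, divergence-free field. Then on some interval $[0,T]$ there is exactly one weak solution obeying the energy inequality, and
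$$\omega(x,t)=\log_+\big(r_0/d_t(x)\big)\,W(x,t)+b(x,t).$$
Here $d_t$ is the distance to $\phi_t(\Gamma_0)$, the field $W$ is Hölder continuous and tangent to that curve, and $b$ is bounded.

To our knowledge, this is the first existence and uniqueness theorem for three-dimensional flows with unbounded vorticity and no symmetry. The closest results concern vortex patches [GSR, S], which have bounded vorticity and Lipschitz velocity, and point singularities under a finite symmetry group [V]. In the plane, uniqueness can fail for vorticity lying in every $L^p$ with $p<\infty$ [Cho, Coi, HQSZ]. Beyond Yudovich's class it is known for certain steady data [BCo, HQSZ], in symmetry classes [EMS], and for Baire generic data [G].

The main difficulty is that the filament is strained in its normal planes. The level circles of $\mathcal M$ become ellipses, and each ellipse adds to the strain on all those inside it. A direct estimate allows distortion of size $e^{Ct\mathcal M}$. However, if $z$ is the eccentricity and $\Lambda$ the strain at the level $\mathcal M=m$, then to first order
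$$\partial_tz=imz+\Lambda,\qquad \partial_m\Lambda=-\tfrac i2z .$$
The steady solution $\Lambda=m^{1/2}$, $z=im^{-1/2}$ shows what to expect. The strain may diverge at the filament, but the rotation diverges faster, and the core stays round.

In §1 we prove a nonlinear, time-dependent form of this statement. In §2 we control vortex stretching and reduce each cross-section to the system of §1. Several ingredients are borrowed. Nested Kirchhoff ellipses are the model of Legras and Dritschel [LD], and extracting the linear part of the velocity scale by scale follows Kiselev and Šverák [KS]. The Laplace transform analysis of a vortex goes back to [BDL]. In §2 we use the commutator structure of striated vorticity [Che, GSR], a decreasing Hölder exponent as in [BCh], and Lundgren's change of variables [Lu].

## 1. Propagation of singularities for a strained planar vortex

Identify $\mathbb R^2$ with $\mathbb C$ and write $\langle\xi\rangle=(1+\xi^2)^{1/2}$. The velocity induced by a vorticity $f$, relative to that of the origin, is
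$$V[f](x)=\frac i{2\pi}\int\Big(\frac1{\bar x-\bar x'}+\frac1{\bar x'}\Big)f(x')\,dx' .$$
Fix $C_0\ge1$. In this section all implicit constants depend only on $C_0$.

Let $\varepsilon>0$ be small. Let $m$ be a smooth concave function on $[0,\infty)$, constant for large $s$, with $m(0)=0$ and $0\le m'\le C_0\varepsilon$. Set
$$\mu(s)=\varepsilon e^{-s/10}+\int_0^se^{-(s-s')/10}m'(s')\,ds' .$$
Then $m'\lesssim\mu\lesssim\varepsilon$, and $\mu(s')\lesssim\mu(s)$ for $s'\ge s$. We will use freely that $e^{-s/10}\lesssim\langle m(s)\rangle^{-2}$ and $\langle m(s)\rangle\lesssim\langle s-s'\rangle\langle m(s')\rangle$. If $\Phi>0$ satisfies $\Phi(m_1)\lesssim\langle m_1-m_2\rangle^3\Phi(m_2)$, then Fubini's theorem gives
$$\int_0^s\Phi(m)\,\mu\,ds'\lesssim\int_0^{1+m(s)}\Phi(m)\,dm.\tag{3}$$

Particles are labelled by $a$ in the closed unit disc, and we always write $|a|=e^{-s}$. Let $T\le1$. Let $y(a,t)$ be smooth for $0\le t\le T$ and $C_0$-bi-Lipschitz in $a$, with $y(a,0)=a$ and $y(0,t)=0$. Functions of $a$ are also regarded as functions of $y$, extended by zero. We make three assumptions.

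**(A1)** $\;\big|\partial_ty-\Lambda_0(t)\bar y-V[m+\varpi](y)\big|\le C_0\varepsilon|a|^{11/10}$, where $|\Lambda_0|\le C_0\varepsilon$.

**(A2)** $\;\varpi(a,t)=\int_0^tg(t')\cdot\partial_1y(a,t')\,dt'$, where $\|g\|_{C^{99/100}}\le C_0\varepsilon$.

**(A3)** The matrix $N=(\partial_t\nabla y)(\nabla y)^{-1}$ satisfies $|\operatorname{tr}N|\le C_0\varepsilon|a|^{1/2}$. Moreover $|N(a)-N(a')|\le C_0\mu(s)$ when $|a|/2\le|a'|\le|a|$.

Thus $m$ is the vortex and $\Lambda_0$ is an external strain. In the application, $\varpi$ is the background vorticity that gets tilted into the direction of the filament.

**Theorem 1** (persistence of a round core). *If $\varepsilon$ is small enough, depending only on $C_0$, then*
$$\operatorname{dist}\big(\nabla y,SO(2)\big)\lesssim\varepsilon,\qquad\Big|\frac{|y(a,t)|}{|a|}-1\Big|\lesssim\varepsilon\langle m(s)\rangle^{-1/3}.$$

The point is that the constants do not depend on $\sup m$.

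*Proof.* Let $D_s=y(\{|a|<e^{-s}\})$, so that $V[m]=\int_0^\infty V[1_{D_{s'}}]\,m'(s')\,ds'$. The strain produced by $D_s$, and by $\varpi$ on its boundary, is measured by
$$w(s,t)=\frac1\pi\,\mathrm{p.v.}\!\int_{D_s}\frac{dx}{\bar x^2},\qquad w_\varpi(s,t)=\frac1\pi\int_0^{2\pi}\varpi\,\frac{|a|^2}{\bar y^2}\det\nabla y\,d\vartheta,\quad a=e^{-s+i\vartheta}.$$
Clearly $|w|\lesssim1$ and $|\varpi|+|w_\varpi|\lesssim\varepsilon$. By (A3), $\det\nabla y=1+O(\varepsilon|a|^{1/2})$. Expanding in powers of $e^{2i\vartheta}$ shows that
$$\int_0^{2\pi}\big(\overline{\mathsf Ae^{i\vartheta}}\big)^{-2}d\vartheta=0\quad\text{for every real matrix $\mathsf A$ with }\det\mathsf A>0.\tag{4}$$
Since $y$ is smooth, $w_\varpi$ therefore decays exponentially in $s$. Hence
$$\Lambda(s,t)=\Lambda_0(t)-\frac i2\int_0^s(m'w+w_\varpi)\,ds'$$
is bounded, though not by a uniform constant. Define $z(s,t)$ by
$$\partial_tz=2i\Omega z+\Sigma-\bar\Sigma z^2,\qquad z(s,0)=0,\tag{5}$$
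where
$$2\Omega=m+\int_s^\infty e^{-2(s'-s)}m'\,ds',\qquad\Sigma=\Lambda-\frac i2\int_s^\infty e^{-4(s'-s)}z\,m'\,ds' .\tag{6}$$
This is an ODE in $C_b([0,\infty))$. It preserves $|z|<1$, so it is solvable on $[0,T]$.

Let $A(s,t)x=\alpha x+\beta\bar x$ be the area-preserving flow of the linear field $\mathcal L_sx=i\Omega x+\Sigma\bar x$. Then
$$z=\beta/\bar\alpha,\qquad|\alpha|^2=(1-|z|^2)^{-1},\qquad\partial_t\alpha=(i\Omega+\Sigma\bar z)\alpha.\tag{7}$$
We compare $D_s$ with the ellipse $\mathcal E_s=A\{|a|<e^{-s}\}$. Let
$$\rho(s,t)=\max_{|a|=e^{-s}}\big|\log(e^s|A^{-1}y|)\big|,\qquad\mathcal A_s=\big\{x:\big|\log(e^s|A^{-1}x|)\big|\le\rho\big\}.$$
The layer $\mathcal A_s$ contains the boundaries of $D_s$ and $\mathcal E_s$, and their symmetric difference.

Finally, put $Z(s,t)=\int_0^te^{-imt'/2}z\,dt'$. For a function of time define
$$\|f\|_{(m)}=\inf\Big\{\sum_{j=-1}^1\|f_j\|_{BV}+\|f_*\|_\infty+\langle m\rangle^{1/2}\|f_*\|_2\ :\ f=\sum_{j=-1}^1e^{ijmt/2}f_j+f_*\Big\},$$
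where $\|\cdot\|_{BV}$ is the supremum plus the total variation. This norm dominates $\|f\|_\infty$, and $\|kf\|_{(m)}\lesssim\|k\|_{BV}\|f\|_{(m)}$.

Fix a small absolute constant $\eta$. Suppose that, with all norms taken over $[0,T']$, we have for every $s$
$$\langle m\rangle^{1/3}\|z\|_\infty+\langle m\rangle^{1/2}\|z\|_2+\langle m\rangle^{11/12}\|Z\|_{(m)}+\langle m\rangle^{-1/2}\|\Sigma\|_2+\langle m\rangle^{7/8}\|\rho\|_\infty\le\eta.\tag{8}$$
Because $m$ is bounded and $y$ is smooth, the supremum in $s$ of the left side is continuous in $T'$, and it vanishes at $T'=0$. We will improve $\eta$ to $C\varepsilon$. Note that by (7) and (8),
$$\alpha_0:=e^{-imt/2}\alpha\quad\text{satisfies}\quad\|\alpha_0\|_{BV}\lesssim1+\|\Sigma\|_2\|z\|_2\lesssim1.\tag{9}$$

*Step 1: the velocity on a layer.* Consider the divergence-free field
$$U_s(x)=\Lambda_0\bar x+V[m+\varpi](x)-\mathcal L_sx .$$
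We claim that for $x\in\mathcal A_s$,
$$e^s|U_s(x)|\lesssim\varepsilon,\qquad e^{2s}\big|A^{-1}x\cdot A^{-1}U_s(x)\big|\lesssim\mathcal I(s,t).\tag{10}$$
Here, with $l=|s-s'|$ and with subscripts indicating the level,
$$\mathcal I=\int_0^\infty e^{-l}(1+l^{-4/5})\big(\rho_s+\rho_{s'}+|z_s|^{7/4}+|z_{s'}|^{7/4}\big)m'(s')\,ds'+\sup_{s'}\,e^{-l/2}\max_{|a'|=e^{-s'}}|\varpi(a',t)| .$$

With $R=e^{s-s'}$, the definition of $\mathcal L_s$ gives
$$U_s=\Big(V[\varpi]+\frac i2\bar x\int_0^sw_\varpi\,ds'\Big)+\int_0^\infty U_{s,s'}\,m'(s')\,ds',$$
$$U_{s,s'}=V[1_{D_{s'}}]-\frac i2\begin{cases}x-w_{s'}\bar x,&s'<s,\\R^2x-R^4z_{s'}\bar x,&s'>s.\end{cases}$$
The kernel of $V$ equals $-\frac i{2\pi}\bar x/\bar x'^2+O(|x|^2|x'|^{-3})$ for $|x'|\ge2|x|$, and it is $O(1/|x'|)$ for $|x'|\le|x|/2$. Summing over dyadic annuli bounds the first bracket by $Ce^{-s}$ times the last term of $\mathcal I$.

To estimate $U_{s,s'}$, rescale so that $e^{-s}=1$. Put $\zeta=|z_s|+|z_{s'}|+\rho_s+\rho_{s'}$ and let $C_1$ be a large absolute constant.

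If $l\le C_1\zeta$, then $D_{s'}$ differs from the unit disc only within an annulus of width $O(\zeta)$. Also $|x|=1+O(\zeta)$ and $w_{s'}=O(\zeta)$. Hence
$$|U_{s,s'}|\lesssim\zeta\log(1/\zeta)\lesssim\zeta^{7/4}l^{-4/5}.$$

If $l>C_1\zeta$, then $x$ is at distance $\gtrsim\min(l,1)$ from $\mathcal A_{s'}$. Replace $D_{s'}$ by $\mathcal E_{s'}$ and $w_{s'}$ by $z_{s'}$, which is the value of $w$ for that ellipse. By the kernel bounds, the error is $O(\rho_{s'}\log(2/l))$ for $l\le1$ and $O(\rho_{s'}e^{-l})$ for $l\ge1$. Kirchhoff's formulas [La, §159] state that
$$V[1_{\mathcal E_{s'}}](x)=\frac i2(x-z_{s'}\bar x)\ \text{ inside},\qquad V[1_{\mathcal E_{s'}}](x)=\frac{iR^2}{\bar x\big(1+\sqrt{1-4\bar cR^2/\bar x^2}\big)}\ \text{ outside},$$
where $c=z_{s'}/(1-|z_{s'}|^2)$. For $s'<s$ nothing is left. For $s'>s$ we expand the square root and use $|x|=1+O(\zeta)$. What is left is
$$\frac{ix}2\Big(R^2(|x|^{-2}-1)+2R^4\operatorname{Re}\frac{z_{s'}\bar x}x\Big)+O(R^2\zeta^2).$$
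The bracket is real and of size $O(R^2\zeta)$. Since $A^{-1}x\cdot A^{-1}(ix)=O(|z_s|)$, the contribution to the second quantity in (10) is $O(R^2\zeta^2)$. Integrating in $s'$ and using $m'\lesssim\varepsilon$ proves both parts of (10).

*Step 2: the gradient.* Let $|a|=|a'|=e^{-s}$. By (A3), $|N(\varrho a')-N(a)|\lesssim\mu(s)\log(e/\varrho)$ for $0<\varrho\le1$. Integrating along the ray from $0$ to $a'$ gives
$$\partial_ty(a')=N(a)y(a')+O(\mu e^{-s}).\tag{11}$$
By (A1) and (10), we also have $\partial_ty(a')=\mathcal L_sy(a')+O(\varepsilon e^{-s})$. The vector $y(a')$ takes every direction, so $N(a)=\mathcal L_s+O(\varepsilon)$. Therefore
$$\nabla y=AP,\qquad P|_{t=0}=I,\qquad|\partial_tP|\lesssim\varepsilon.\tag{12}$$

*Step 3: the tilted vorticity.* Fix $s$. Let $P_0(t)$ be the value of $P$ at $a=e^{-s}$, and put $G=\int_0^t(AP_0)^{\mathsf T}g\,dt'$. We claim that
$$\|G\|_{(m)}\lesssim\varepsilon\langle m\rangle^{-7/8}.\tag{13}$$
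This is clear for $m\le1$, so let $m\ge1$. The components of $G$ are real parts of sums of terms $\int_0^t\alpha k$ and $\int_0^t\beta k$, with $\|k\|_{C^{99/100}}\lesssim\varepsilon$. Mollifying $k$ at scale $m^{-2}$ changes these terms by $O(\varepsilon/m)$ in $BV$. We may thus assume $\|k\|_{BV}\lesssim\varepsilon m^{1/50}$. Now $\alpha=e^{imt/2}\alpha_0$ and $\beta=\bar\alpha_0\,\partial_tZ$, so
$$\int_0^t\alpha k=\frac2{im}\Big(\big[e^{imt'/2}\alpha_0k\big]_0^t-\int_0^te^{imt'/2}\,d(\alpha_0k)\Big),\qquad\int_0^t\beta k=Z\bar\alpha_0k-\int_0^tZ\,d(\bar\alpha_0k).$$
By (8) and (9), both have norm $\lesssim\varepsilon m^{1/50-11/12}$. This proves (13).

For $a=e^{-s+i\vartheta}$, (A3) and (11) give
$$\nabla y=AP_0(I+R_1),\qquad e^sy=AP_0(e^{i\vartheta}+R_2),$$
where $R_j=0$ at $t=0$ and $|\partial_tR_j|\lesssim\mu$. Integrating by parts in (A2),
$$\varpi=G_1+G\cdot R_1e_1-\int_0^tG\cdot\partial_tR_1e_1\,dt'.$$
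In particular
$$|\varpi|\lesssim\varepsilon\langle m\rangle^{-7/8}.\tag{14}$$
Put $X_0=P_0e^{i\vartheta}$ and $X=X_0+P_0R_2$. By (4),
$$\pi w_\varpi=\int(\varpi-G_1)\big(\overline{AX}\big)^{-2}d\vartheta+G_1\int\Big(\big(\overline{AX}\big)^{-2}-\big(\overline{AX_0}\big)^{-2}\Big)d\vartheta+O(\varepsilon^2e^{-s/2}).$$
As a function of $X$ near the unit circle, $(\overline{AX})^{-2}-\alpha^2\bar X^{-2}$ is $O(|z|)$ in $C^1$. Hence
$$w_\varpi=\alpha^2(G_1k_1+G_2k_2+k_3)+O\big(\mu|z|\,\|G\|_\infty+\varepsilon^2e^{-s/2}\big),$$
with $\|k_1\|_{BV}+\|k_2\|_{BV}\lesssim\mu$ and $\|k_3\|_{BV}\lesssim\mu\|G\|_\infty$. By (8), (9) and (13),
$$\|e^{-imt}w_\varpi\|_{(m)}\lesssim\varepsilon\mu\langle m\rangle^{-7/8}.\tag{15}$$

*Step 4: the deviation from an ellipse.* We have $\int|z|^{7/4}dt\le\|z\|_2^{7/4}\le\langle m\rangle^{-7/8}$. So (8), (14) and $m'\lesssim\varepsilon$ give
$$\int_0^{T'}\mathcal I\,dt\lesssim\varepsilon\langle m\rangle^{-7/8}.$$
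Fix $s$. For $|a'|\le e^{-s}$, the point $Y=A(s,t)^{-1}y(a',t)$ obeys
$$\partial_tY=\tilde U(Y)+O(\varepsilon e^{-11s/10}),\qquad\tilde U=A^{-1}U_s\circ A .$$
Take $|a'|=e^{-s}$ and integrate $\partial_t\log|Y|$ using (10). This gives
$$\rho\lesssim\varepsilon\langle m\rangle^{-7/8}.\tag{16}$$

Next consider $Q=\pi^{-1}e^{4s}\int_{|a'|<e^{-s}}Y^2\,da'$, which vanishes at $t=0$. The first bound in (10) holds throughout $D_s$, since $|\mathcal L_{s'}-\mathcal L_s|\lesssim\varepsilon(1+|s-s'|)$. In $\partial_tQ$, take $Y$ as the variable of integration and replace the domain $A^{-1}D_s$ by the disc $\{|Y|<e^{-s}\}$. The total error is $O(\varepsilon e^{-s/10}+\varepsilon\rho)$. What remains is
$$\frac{e^{4s}}\pi\int_{|Y|<e^{-s}}\tilde U\cdot\nabla(Y^2)\,dY=\frac{e^{4s}}\pi\int_{|Y|=e^{-s}}Y^2\,\tilde U\cdot n=O(\mathcal I).$$
Thus $\|Q\|_{BV}\lesssim\varepsilon\langle m\rangle^{-7/8}$.

On $A^{-1}\mathcal A_s$ we have $(\overline{AY})^{-2}=\alpha^2e^{4s}Y^2(1+O(|z|+\rho))$. Consequently
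$$w-z=\frac1\pi\int\big(1_{A^{-1}D_s}-1_{|Y|<e^{-s}}\big)\big(\overline{AY}\big)^{-2}dY=\alpha^2Q+O\big(\rho(|z|+\rho)+\varepsilon e^{-s/2}\big).$$
By (8), (9) and (16),
$$\|e^{-imt}(w-z)\|_{(m)}\lesssim\varepsilon\langle m\rangle^{-7/8}.\tag{17}$$

*Step 5: conclusion.* Let $f=m'(w-z)+w_\varpi$. By (15) and (17),
$$\Lambda=\Lambda_0-\frac i2\int_0^s(m'z+f)\,ds',\qquad\|e^{-imt}f\|_{(m)}\lesssim\varepsilon\mu\langle m\rangle^{-7/8}.\tag{18}$$
Lemma 1 below bounds the first three terms of (8) by $C\varepsilon$. Then (6), (18) and (3) give $\|\Sigma\|_2\lesssim\varepsilon\langle m\rangle^{1/2}$, and (16) handles the last term. So (8) holds on $[0,T]$ with $C\varepsilon$ in place of $\eta$. The theorem follows from (7), (12) and (16). ∎

### 1.1. Decay of the eccentricity

It remains to prove the lemma used in Step 5. This is where the differential rotation of the vortex enters.

**Lemma 1.** *Let $z$ be a bounded solution of (5)–(6) on $[0,T']$, where $\Lambda$ and $f$ satisfy (18) and $|\Lambda_0|\lesssim\varepsilon$. If $\varepsilon$ is small, then for all $s$*
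$$\langle m\rangle^{1/3}\|z\|_\infty+\langle m\rangle^{1/2}\|z\|_2+\langle m\rangle^{11/12}\|Z\|_{(m)}\lesssim\varepsilon.\tag{19}$$

*Proof.* Extend $\Lambda_0$ and $f$ by zero for $t>T'$. Write
$$\hat z(s,\xi)=\int_0^\infty e^{-(1+i\xi)t}z\,dt,\qquad\Pi=1+i(\xi-m),\qquad\sigma=|\Pi|=\langle\xi-m\rangle .$$
Say that $H(\xi)$ *majorizes* $(z,\Lambda)$ if, for all $s$,
$$\sigma^{1/2}|\hat z|+\sigma^{-1/2}|\hat\Lambda|\le h(\xi):=\langle\xi\rangle^{-1/2}H(\xi).$$

*Step 1: the left side of (19) is $\lesssim\|H\|_3$.* By Hölder's inequality,
$$\|\hat z\|_1\le\|H\|_3\,\|(\langle\xi\rangle\sigma)^{-1/2}\|_{3/2}\lesssim\langle m\rangle^{-1/3}\|H\|_3,$$
$$\|\hat z\|_2\le\|H\|_3\,\|(\langle\xi\rangle\sigma)^{-1/2}\|_6\lesssim\langle m\rangle^{-1/2}\|H\|_3 .$$
For $Z$ we may assume $m\ge16$. We have $|\hat Z(\xi)|=\langle\xi\rangle^{-1}|\hat z(\xi+m/2)|$. This is $\lesssim m^{-1}\langle\xi\rangle^{-1}H(\xi+m/2)$ for $|\xi|\le m/4$, and $\lesssim m^{-1}|\hat z(\xi+m/2)|$ otherwise. Therefore
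$$m\|\hat Z\|_1+m^{11/12}\|\langle\xi\rangle\hat Z\|_{L^2(|\xi|\le\sqrt m)}+m^{17/12}\|\hat Z\|_{L^2(|\xi|\ge\sqrt m)}\lesssim\|H\|_3 .$$
In the definition of $\|Z\|_{(m)}$, take the low frequencies as $f_0$ and the high frequencies as $f_*$.

*Step 2: the linear problem.* Given a source $n$, consider
$$\partial_tz=imz+\Lambda+n,\qquad z(s,0)=0,\qquad\Lambda=\Lambda_0-\frac i2\int_0^s(m'z+f)\,ds'.\tag{20}$$
Since $\partial_s\Pi=-im'$, the solution is
$$\hat z=\frac{\hat\Lambda+\hat n}\Pi,\qquad\frac{\hat\Lambda}{\Pi^{1/2}}=\frac{\hat\Lambda_0}{(1+i\xi)^{1/2}}-\frac i2\int_0^s\Big(\frac{\hat f}{\Pi^{1/2}}+\frac{m'\hat n}{\Pi^{3/2}}\Big)ds'.$$
As $m$ is bounded, the multipliers that give $\hat z$ and $\hat\Lambda$ are bounded and holomorphic for $\operatorname{Im}\xi<0$. So these formulas do define functions supported in $t\ge0$. The solution is majorized by $C(|\hat\Lambda_0|+H_f+H_n)$, where
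$$H_f=\langle\xi\rangle^{1/2}\int_0^\infty\sigma^{-1/2}|\hat f|\,ds,\qquad H_n=\langle\xi\rangle^{1/2}\Big(\sup_s\sigma^{-1/2}|\hat n|+\int_0^\infty\sigma^{-3/2}|\hat n|\,m'\,ds\Big).$$
By the Hausdorff–Young inequality, $\|\hat\Lambda_0\|_3\lesssim\varepsilon$. By the same inequality and (18),
$$|\hat f|\lesssim\varepsilon\mu\Big(\langle m\rangle^{-7/8}\sum_{j=1}^3\langle\xi-jm/2\rangle^{-1}+\langle m\rangle^{-11/8}\varphi(s,\xi)\Big),\qquad\|\varphi(s,\cdot)\|_3\le1 .$$
For the first part, use (3) and split the $m$-integral at $|\xi|/4$. Its contribution to $H_f$ is $O(\varepsilon\langle\xi\rangle^{-3/8})$, which lies in $L^3$.

For the second part, use $\langle\xi\rangle^{1/2}\sigma^{-1/2}\le1+\langle m\rangle^{1/2}\sigma^{-1/2}$. The term $1$ is handled by Minkowski's inequality and (3). For the other term,
$$\int\langle m\rangle^{-7/8}\sigma^{-1/2}\varphi\,\mu\,ds\le\Big(\int(\langle m\rangle\sigma)^{-3/4}\mu\,ds\Big)^{2/3}\Big(\int\langle m\rangle^{-9/8}\varphi^3\mu\,ds\Big)^{1/3}.$$
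By (3), the first factor is bounded and the second is bounded in $L^3(d\xi)$. Hence $\|H_f\|_3\lesssim\varepsilon$.

*Step 3: the nonlinearity.* Choose $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$. On $[0,T']$, equation (5) is (20) with
$$n=i(2\Omega-m)z+(\Sigma-\Lambda)-\chi(t)\bar\Sigma z^2.\tag{21}$$
We claim that if $H$ majorizes $(z,\Lambda)$, then
$$\|H_n\|_3\lesssim\varepsilon\|H\|_3+\|H\|_3^3.\tag{22}$$
By (6), the transforms of the first two terms of (21) are $O(\varepsilon h\sigma^{-1/2})$, so these terms contribute $O(\varepsilon H)$. It also follows that $|\hat\Sigma|\lesssim h\sigma^{1/2}$.

For the cubic term, write $e^{-t}\chi\bar\Sigma z^2=(e^{-t}z)\,\overline{(e^{-t}\Sigma)}\,(\chi e^{2t}\cdot e^{-t}z)$. The factor $\chi e^{2t}$ only replaces $H$ by its convolution with a rapidly decaying function, and we absorb this into $H$. The transform of the cubic term is then bounded by
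$$C\iint\sigma_1^{-1/2}\sigma_2^{1/2}\sigma_3^{-1/2}h(\xi_1)h(\xi_2)h(\xi_3)\,d\xi_1d\xi_3,\qquad\xi=\xi_1-\xi_2+\xi_3,\quad\sigma_j=\langle\xi_j-m\rangle .$$
The key observation is that $m$ cancels from the frequency relation, so $\sigma_2\le\sigma+\sigma_1+\sigma_3$. Thus
$$\Big(\frac{\sigma_2}{\sigma\sigma_1\sigma_3}\Big)^{1/2}\le(\sigma_1\sigma_3)^{-\frac12}+(\sigma\sigma_1)^{-\frac12}+(\sigma\sigma_3)^{-\frac12}\lesssim\big(\sigma^{-\frac12}+\sigma_1^{-\frac12}+\sigma_3^{-\frac12}\big)\sum_{j<k}\langle\xi_j-\xi_k\rangle^{-\frac12}.$$
The last inequality holds because, in each product of two $\sigma$'s, the larger one controls the difference of the two frequencies. The bracket on the right is bounded, and so is its integral against $\sigma^{-1}dm$.

Now use $\langle\xi\rangle^{1/2}\le\sum_i\langle\xi_i\rangle^{1/2}$ and test against a function of $\xi$ in $L^{3/2}$. We must bound integrals over $\mathbb R^3$ of products of five functions, evaluated at the linear forms $\xi,\xi_1,\xi_2,\xi_3$ and $\xi_j-\xi_k$. These are the test function, one factor $H\in L^3$, two factors $h$ with $\|h\|_{5/4}\lesssim\|H\|_3$, and $\langle\cdot\rangle^{-1/2}\in L^{5/2}$.

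We apply Hölder's inequality to triples of linearly independent forms, with the following weights. Let $l$ be the index other than $j,k$.

- Each of the four triples made of $\xi_j-\xi_k$, one of $\xi_j,\xi_k$, and one of $\xi,\xi_l$ has weight $1/10$.
- The triple obtained from $\xi,\xi_1,\xi_2,\xi_3$ by omitting a form with exponent $p$ has weight $4/5-1/p\ge0$.

The weights sum to $1$, and a form with exponent $p$ receives total weight $1/p$. So the integral is at most a constant times the product of the five norms. This proves (22).

*Step 4: iteration.* Solve (20) repeatedly, starting from $n=0$ and computing each new $n$ from the previous iterate by (21). By Steps 2 and 3, every iterate has a majorant with $\|H\|_3\lesssim\varepsilon$. By Step 1, every iterate satisfies (19). On $[0,T']$ these are uniformly bounded Picard iterates for a locally Lipschitz ODE in $C_b([0,\infty))$. They therefore converge uniformly to $z$, and (19) passes to the limit. ∎

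## 2. Propagation of singularities in 3D Euler

Let $\Gamma_0\subset\mathbb R^3$ be a finite disjoint union of smooth, oriented, embedded closed curves $\Gamma^i$, with strengths $\gamma_i\ne0$. Let $d_0$ be the distance to $\Gamma_0$. Choose $\mathsf m_L$ so that $\{d_0<3\mathsf m_L\}$ is a tubular neighborhood. On it, let $\tau$ be the unit tangent at the nearest point of $\Gamma_0$.

The gradient of the arclength coordinate is parallel to $\tau$, so $\operatorname{div}\tau=0$. Also $\tau\cdot\nabla d_0=0$. Multiplying by a cutoff in $d_0$, we obtain a field $W_0\in C_c^\infty$ with
$$\operatorname{div}W_0=0,\qquad W_0\cdot\nabla d_0=0,\qquad W_0=\gamma_i\tau\ \text{ within distance }2\mathsf m_L\text{ of }\Gamma^i .$$

Let $L:(0,\mathsf m_L]\to(0,\infty)$ be such that $L(r)/r$ is nonincreasing. This holds for every concave modulus. Let $\mathcal M$ be given by (2).

### 2.1. Propagation of logarithmic filaments

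**Theorem 2** (propagation of singular filaments). *Let $b_0$ be a compactly supported, Lipschitz, divergence-free field, and let*
$$\omega_0=\mathcal M(d_0)W_0+b_0 .$$
*There are $T,C>0$ and an energy-conserving weak solution $u\in C([0,T];L^2(\mathbb R^3))$ of the Euler equations with initial vorticity $\omega_0$. The velocity is uniformly log-Lipschitz, and the following hold for $0\le t\le T$.*

1. *The flow satisfies $\frac12|x-x'|\le|\phi_t(x)-\phi_t(x')|\le2|x-x'|$.*

2. *The field $W=(\nabla\phi_tW_0)\circ\phi_t^{-1}$ is bounded in $C^{2/3}$. Along $\Gamma_t=\phi_t(\Gamma_0)$ it is tangent and does not vanish. With $d_t=\operatorname{dist}(\cdot,\Gamma_t)$,*
$$\omega=\mathcal M(d_t)W+b,\qquad\|b(t)\|_{L^\infty}\le C .$$

3. *If $0<d_0(x)\le\mathsf m_L$ and $p_0$ is the point of $\Gamma_0$ nearest to $x$, then*
$$\bigg|\frac{d_t(\phi_t(x))}{d_0(x)}-\Big(\frac{|W_0(p_0)|}{|W(\phi_t(p_0),t)|}\Big)^{1/2}\bigg|\le\frac C{(1+\mathcal M(d_0(x)))^{1/3}}.$$

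**Remark 1** (rigidity of the core). When $\mathcal M$ is unbounded, the third statement says that thin tubes around the filament stay asymptotically circular, whatever the ambient strain. Their radii change only by the factor that stretching and incompressibility impose.

*Proof.* By scaling, assume $\mathsf m_L=1$. Then $M(s)=\mathcal M(e^{-s})$ vanishes for $s\le0$, and it is concave, nondecreasing and Lipschitz on $[0,\infty)$.

In Steps 1–5 we prove a priori estimates. There we assume instead that $b_0$ and $M$ are smooth, that $M=0$ for $s\le-1/2$, and that $M$ is nondecreasing, concave on $[0,\infty)$, and constant for large $s$. The data are then smooth. Constants may depend on $\Gamma_0$, $W_0$, $\sup M'$, $\|b_0\|_{C^1}$ and the support of $b_0$. They do not depend on $\sup M$, or on the time $T\le1$ to be chosen.

Put $F=\nabla\phi_t$, $q_0=M(\log(1/d_0))$, $q=q_0\circ\phi_t^{-1}$ and $B=(Fb_0)\circ\phi_t^{-1}$. Cauchy's formula reads
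$$\omega=qW+B .$$
Define
$$\mu_M(s)=e^{-s/10}+\int_0^se^{-(s-s')/10}M'(s')\,ds',\qquad\theta(r)=r^{-1/4}\mu_M(\log(1/r))\quad(r\le1),$$
and $\theta(r)=1$ for $r\ge1$. As in §1, $M'\lesssim\mu_M\lesssim1$. The function $\theta$ is nonincreasing, $\theta(r)\ge r^{-3/20}$, and $\theta(r')\lesssim(r/r')^{1/4}\theta(r)$ for $r'\le r$. Let $[f]_t$ be the best constant in
$$|f(x)-f(x')|\le[f]_t\,|x-x'|^{1/4}\big(\theta(d_t(x))+\theta(d_t(x'))\big).$$
Let $\kappa(t)=\frac34-\frac t{12T}$. On an initial subinterval of $[0,T]$ on which the smooth solution exists, assume that
$$|F|,\,|F^{-1}|\le2,\qquad[F]_0\le1,\tag{23}$$
$$|(FW_0)(x)-(FW_0)(x')|\le(1+\|\nabla W_0\|_\infty)\,|x-x'|^{\kappa(t)}\quad\text{for }|x-x'|\le1.\tag{24}$$
We will strictly improve these bounds when $T$ is small. By (23), $d_t\circ\phi_t$ and $d_0$ agree within a factor of $2$, and $\omega$ is bounded in every $L^k$ with $k<\infty$. So $u$ is bounded and $\omega$ is supported in a fixed ball.

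*Step 1: the velocity gradient.* For $r=e^{-s}\le r'=e^{-s'}\le1$,
$$M(s)-M(s')\lesssim\int_{s'}^s\mu_M\lesssim\mu_M(s)\big((r'/r)^{1/10}-1\big)\le\theta(r)(r'-r)^{1/4}.$$
Hence $[q_0]_0\lesssim1$. Since also $q_0\lesssim\theta(d_0)$, the bounds (23)–(24) give $[\omega]_t\lesssim1$.

For $r'\le r$, the set $\{d_t\le r'\}$ fills a fraction $O((r'/r)^2)$ of any ball of radius $r$. So the $L^2$ mean oscillation of $\omega$ on $B(x,r)$ satisfies
$$\operatorname{osc}(\omega;x,r)\lesssim r^{1/4}\,\theta\big(\max(r,d_t(x))\big).$$
The same bound holds for $\nabla u$, by the standard estimate for singular integrals (cf. [P])
$$\operatorname{osc}(\nabla u;x,r)\lesssim\sum_{k\ge0}2^{-k}\operatorname{osc}(\omega;x,2^kr).$$
Telescoping over dyadic balls, and using $\int_0^s\mu_M\lesssim1+M(s)$, we obtain
$$\|\omega\|_{BMO}+\|\nabla u\|_{BMO}+[\nabla u]_t\lesssim1,\qquad|\nabla u|\lesssim1+q\lesssim\log(e+1/d_t).\tag{25}$$

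*Step 2: vortex stretching.* Let $S=W\cdot\nabla u$, so that $\partial_t(FW_0)=S\circ\phi_t$. The Lie bracket $J=W\cdot\nabla\omega-\omega\cdot\nabla W$ is the push-forward of its initial value. That value is $W_0\cdot\nabla b_0-b_0\cdot\nabla W_0$, because $W_0\cdot\nabla q_0=0$. So $J$ is bounded and compactly supported.

Write the Biot–Savart law as $u_i=K_{ik}*\omega_k$, and let $T_{ijk}f=\partial_j(K_{ik}*f)$. Since $W$ and $\omega$ are divergence-free, $\partial_j(W_j\omega_k)=\partial_j(\omega_jW_k)+J_k$ and $T_{ijk}\omega_j=0$. Hence
$$S_i=[W_j,T_{ijk}]\omega_k-[W_k,T_{ijk}]\omega_j+K_{ik}*J_k .$$
The last term is bounded and log-Lipschitz. The commutators have the form
$$\int k(x-x'')\big(W(x)-W(x'')\big)\omega(x'')\,dx'',$$
where $k$ is homogeneous of degree $-3$ with zero spherical mean. By (25), averages of $|\omega|$ over balls of radius $r$ are $O(\log(e+1/r))$. So the commutators are bounded.

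Compare their values at $x$ and $x'$, with $h=|x-x'|\le2$. The region $|x''-x|\le2h$ contributes $O(h^\kappa\log(4/h))$. Outside it, the term containing the difference of the kernels obeys the same bound. What remains is
$$\big(W(x)-W(x')\big)\int_{|x''-x|>2h}k(x-x'')\omega(x'')\,dx'' ,$$
and each dyadic shell adds $O(\|\omega\|_{BMO})$ to this integral. Thus
$$|S|\lesssim1,\qquad|S(x)-S(x')|\lesssim h^{\kappa(t)}\log(4/h)\lesssim h^{1/2}.\tag{26}$$
For $h\le1$ we have $\int_0^th^{\kappa(t')}\log(4/h)\,dt'\lesssim Th^{\kappa(t)}$. This improves (24) when $T$ is small.

*Step 3: the motion of the tangent.* Fix $p_0\in\Gamma_0$. Put $p(t)=\phi_t(p_0)$ and $W(p,t)=\lambda e$, with $\lambda>0$ and $|e|=1$. Then $\lambda/\lambda(0)\in[\frac12,2]$ and $\frac d{dt}(\lambda e)=S(p,t)$. We claim that
$$\|\dot\lambda\|_{C^{99/100}}+\|\dot e\|_{C^{99/100}}\lesssim1.\tag{27}$$
Let $\psi_\sigma$ be the flow of $W_0$ and put $\mathsf c(\sigma,t)=\phi_t(\psi_\sigma p_0)$. Then $\partial_\sigma\partial_t\mathsf c=S(\mathsf c)$, so by (26)
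$$S(p,t)=\sigma^{-1}\big(\partial_t\mathsf c(\sigma,t)-\partial_t\mathsf c(0,t)\big)+O(\sigma^{1/2}).$$
Also $\partial_t^2\mathsf c=-\nabla\mathsf P(\mathsf c)$, where the pressure solves $-\Delta\mathsf P=\operatorname{tr}(\nabla u)^2$. So $\nabla^2\mathsf P$ is bounded in $L^k$ for every $1<k<\infty$, and $\nabla\mathsf P$ is uniformly Hölder with exponent $199/200$. The increment of $S(p,t)$ between times $t$ and $t'$ is therefore $O(|t-t'|\sigma^{-1/200}+\sigma^{1/2})$. Choosing $\sigma=|t-t'|^2$ proves (27).

*Step 4: reduction to a cross-section.* Let $E(t):\mathbb C\to e^\perp$ be a positively oriented isometry, transported by $\dot E=-e\,\dot e^{\mathsf T}E$. Choose $E(0)$ so that $\mathsf b=E(0)^{\mathsf T}b_0(p_0)$ is real. For $r=|a|\le r_1$, put $\mathbf a=p_0+E(0)a$ and
$$x(a,t)=\phi_t(\mathbf a)=p+Ey(a,t)+y_3(a,t)\,e .$$
Here $r_1=e^{-s_1}$ is a small constant independent of $T$. We show that $y$, suitably rescaled, satisfies the hypotheses of §1.

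First we check the geometry. By (24),
$$\phi_t(\psi_\sigma\mathbf a)=x(a,t)+\sigma\lambda e+O\big(|\sigma|(|a|+|\sigma|)^{1/2}\big).\tag{28}$$
Apply this at $a'$ with $\sigma=(y_3(a)-y_3(a'))/\lambda=O(|a-a'|)$. Since $W_0$ is orthogonal to the initial disc, $|\mathbf a-\psi_\sigma\mathbf a'|\ge|a-a'|-C\sigma^2$. So for small $r_1$,
$$|y(a)-y(a')|\ge\tfrac12|\mathbf a-\psi_\sigma\mathbf a'|-Cr_1^{1/2}|a-a'|\ge\tfrac14|a-a'| .$$
Thus $y$ is bi-Lipschitz.

By (23) and (28) with $a=0$, the curve $\Gamma_t$ and its tangent line are $O(r^{3/2})$-close within distance $Cr$ of $p$. Consider points $p+Ey'+y_3'e$ with $|y'|\sim r$ and $|y_3'|\lesssim r$. At such points, (24)–(26) give
$$d_t=|y'|+O(r^{3/2}),\qquad(1+q)|W-\lambda e|\lesssim r^{1/2},\qquad\nabla u\,e=\frac{\dot\lambda}\lambda e+\dot e+O(r^{1/2}).\tag{29}$$

Let $v(y')=E^{\mathsf T}\big(u(p+Ey')-u(p)\big)$. We have $\partial_ty=E^{\mathsf T}(u(x)-u(p))-y_3E^{\mathsf T}\dot e$. Integrating (29) along the segment from $p+Ey$ to $x$ gives
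$$\partial_ty=v(y)+O(r^{3/2}).\tag{30}$$
Likewise, $\nabla y=E^{\mathsf T}FE(0)$ and
$$\partial_t(E^{\mathsf T}F)=(E^{\mathsf T}\nabla u\,E)E^{\mathsf T}F+E^{\mathsf T}(\nabla u\,e-\dot e)\,e^{\mathsf T}F .$$
Therefore
$$(\partial_t\nabla y)(\nabla y)^{-1}=E^{\mathsf T}\nabla u(x)E+O(r^{1/2}).\tag{31}$$
By (29) and incompressibility, the trace of (31) and $\operatorname{div}v(y)$ both equal $-\dot\lambda/\lambda+O(r^{1/2})$. By (25), the oscillation of (31) on $\{r/2\le|a|\le r\}$ is $O(\mu_M(\log(1/r)))$.

Next we compute $\operatorname{curl}v(y)=e\cdot\omega(p+Ey)$. On a ball of radius $\sim r$ about $p+Ey$, consider the function $u(\cdot+y_3e)-u(\cdot)-y_3S(p)/\lambda$. It is $O(r^{3/2})$ by (29), and its gradient has $C^{1/4}$ seminorm $O(r^{-1/4})$ by (25). Interpolating at length $r^{7/5}$ shows that its gradient is $O(r^{1/10})$. Hence
$$\operatorname{curl}v(y)=e\cdot\omega(x)+O(r^{1/10})=\lambda M(\log(1/r))+e\cdot B(x)+O(r^{1/10}).$$

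Along the trajectory, $\dot B=\nabla u\,B$. Also $\nabla u^{\mathsf T}e=\nabla u\,e-\omega\times e$, and
$$(\omega\times e)\cdot B=q\,(W\times e)\cdot B=O(r^{1/2}).$$
Finally, $E^{\mathsf T}B=\mathsf b\,\partial_1y+O(r^{1/2})$, because $Fe(0)=W/\lambda(0)$. Combining these facts with (29),
$$\frac d{dt}\frac{e\cdot B}\lambda=\frac{2\dot e\cdot B}\lambda+O(r^{1/2})=g_*\cdot\partial_1y+O(r^{1/2}),\qquad g_*=\frac{2\mathsf b}\lambda E^{\mathsf T}\dot e .$$
We conclude that
$$(\operatorname{div}+i\operatorname{curl})v(y)=c(t)+i\lambda\Theta+O(r^{1/10}),\tag{32}$$
where
$$\Theta=M(\log(1/r))-M(s_1)+\int_0^tg_*\cdot\partial_1y\,dt',\qquad c=-\frac{\dot\lambda}\lambda+i\lambda\Big(M(s_1)+\frac{e(0)\cdot b_0(p_0)}{\lambda(0)}\Big).$$

The operator in (32) is $\partial_1-i\partial_2$, and it sends $V[f]$ to $if$ for complex $f$. So on the image of the disc, $v-\frac c2y-\lambda V[\Theta]$ is the sum of two terms. One is $V[f]$ with $|f|\lesssim|y|^{1/10}$. The other is a bounded antiholomorphic function vanishing at $0$. Each is a bounded multiple of $\bar y$ plus $O(|y|^{11/10})$. By (30),
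$$\partial_ty=\tfrac c2y+\Lambda_*(t)\bar y+\lambda V[\Theta](y)+O(r^{11/10}),\qquad|\Lambda_*|\lesssim1.\tag{33}$$

Now let $\dot\ell=\frac c2\ell$ with $\ell(0)=1$, so that $|\ell|^2=\lambda(0)/\lambda$. Set
$$\varepsilon=2\lambda(0)T,\qquad\tilde t=\frac1\varepsilon\int_0^t\lambda\,dt'\le1,\qquad\tilde y(a,\tilde t)=\frac{y(r_1a,t)}{r_1\ell(t)},$$
$$m(s)=\varepsilon\big(M(s+s_1)-M(s_1)\big),\qquad g=\varepsilon^2\bar\ell g_*/\lambda .$$
The operator $V$ commutes with rotations and dilations, so (33) becomes (A1) for $\tilde y$. Assumption (A2) follows from (27). Assumption (A3) follows from the statements after (31), since $\varepsilon\mu_M(s+s_1)\lesssim\mu(s)$. The constant $C_0$ is independent of $T$ and $p_0$. For small $T$, Theorem 1 therefore gives
$$\operatorname{dist}(\nabla y,SO(2))\lesssim T,\qquad\Big|\frac{|y|}r-\Big(\frac{\lambda(0)}\lambda\Big)^{1/2}\Big|\lesssim\big\langle M(\log(1/r))\big\rangle^{-1/3}.\tag{34}$$

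*Step 5: closing the estimates.* At points with $d_0\ge r_1$, (25) gives $F=I+O(T)$. Any other point is of the form $\mathbf a$ for some $p_0$. There $Fe(0)=W/\lambda(0)=e+O(T)$ by (26). Moreover, by (29),
$$\partial_t(F^{\mathsf T}e)=F^{\mathsf T}(\dot e+\nabla u\,e-\omega\times e)=O(1).$$
So in the frames $(E(0),e(0))$ and $(E,e)$ we have $F=\operatorname{diag}(\nabla y,1)+O(T)$. By (34), $F$ is within $O(T)$ of a rotation. This improves the first part of (23).

For the second part, use
$$F(x,t)-F(x',t)=F(x,t)\int_0^tF(x,t')^{-1}\big(\nabla u(\phi_{t'}x)-\nabla u(\phi_{t'}x')\big)F(x',t')\,dt' .$$
With (25), this gives $[F]_0\lesssim T$.

Fix $T$ small. By continuity, (23)–(24) hold on $[0,T]$ for as long as the smooth solution exists. They imply $\|\omega\|_\infty\le2\|\omega_0\|_\infty$, so by [BKM] it exists on all of $[0,T]$.

*Step 6: removing the regularization.* Return to the data of the theorem. For $n\ge1$, let $M_n(s)$ be a smooth average of $\min(M,M(n))$ over $[s,s+e^{-n}]$. Mollify $b_0$ at scale $e^{-n}$. Steps 1–5 give smooth solutions $u^n$ on a common interval $[0,T]$. By (25) and the Hardy–Littlewood–Sobolev inequality,
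$$\|\nabla u^n\|_\infty\le C_*n,\qquad\|\nabla u^n\|_2\lesssim1,\qquad\|u^n(0)-u_0\|_2\lesssim\|\omega^n(0)-\omega_0\|_{6/5}\lesssim e^{-n}.\tag{35}$$
Decrease $T$ so that $C_*T\le1/2$. The energy estimate gives $\|u^{n'}(t)-u^n(t)\|_2\lesssim e^{(C_*t-1)n}$ for $n'\ge n$. So $u^n$ converges in $C([0,T];L^2)$ to an energy-conserving weak solution $u$, and
$$\|u(t)-u^n(t)\|_2\lesssim e^{(C_*t-1)n}.\tag{36}$$

By (25), the $u^n$ are uniformly log-Lipschitz. Hence they converge uniformly, and so do their flows and inverse flows. The first assertion follows from (23).

By (24), $W^n\to W$ uniformly, with a uniform $C^{2/3}$ bound. Also $|\omega^n-q^nW^n|\le2\|b_0\|_\infty$, and $q^n\to q=\mathcal M(d_0)\circ\phi_t^{-1}$ in $L^1$. Since $M$ is Lipschitz and $\phi_t$ is bi-Lipschitz, $q-\mathcal M(d_t)$ is bounded. This proves the second assertion.

The third assertion follows from (29) and (34) when $d_0\le r_1$, and from the first assertion otherwise. ∎

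**Remark 2** (sharpness of the logarithm). Consider a straight filament with a nonincreasing profile $\mathcal M$. It is steady, and the cylinder of radius $e^{-s}$ rotates at the rate $\int_0^\infty e^{-2s'}M(s+s')\,ds'$. The flow map is Lipschitz only if this rate is Lipschitz in $s$, which forces $\mathcal M(r)\lesssim\log(1/r)$ as $r\to0$. So for stronger singularities the bi-Lipschitz conclusion fails even without curvature or background.

### 2.2. Uniqueness and stability in the energy class

Call $\tilde u$ an *admissible solution with viscosity* $\nu\ge0$ if it is a divergence-free distributional solution of the Euler equations ($\nu=0$) or of the Navier–Stokes equations ($\nu>0$), is weakly continuous in $L^2$, and satisfies
$$\|\tilde u(t)\|_2^2+2\nu\int_0^t\|\nabla\tilde u\|_2^2\,dt'\le\|\tilde u(0)\|_2^2 .$$
For $\nu=0$ the integral is omitted, and nothing is assumed about the vorticity.

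**Theorem 3** (uniqueness and the inviscid limit). *Let $u$ and $T$ be as constructed in Theorem 2, and let $\tilde u$ be any admissible solution with viscosity $\nu$. If $\delta=\|\tilde u(0)-u(0)\|_2+\sqrt\nu\le1$, then*
$$\|\tilde u(t)-u(t)\|_2\le C\delta^{\,1-t/(2T)},\qquad0\le t\le T .$$
*In particular, $u$ is the only admissible Euler solution with its initial data, and Leray solutions with these data converge to $u$ as $\nu\to0$.*

*Proof.* Since $u$ need not be Lipschitz, we compare $\tilde u$ with the smooth solutions $u^n$. The relative energy inequality (see [Li, §4.4]), obtained by testing the equation for $\tilde u$ with $u^n$, reads
$$\|\tilde u-u^n\|_2^2(t)\le\|\tilde u-u^n\|_2^2(0)+\int_0^t\Big(2\|\nabla u^n\|_\infty\|\tilde u-u^n\|_2^2+\frac\nu2\|\nabla u^n\|_2^2\Big)dt' .$$
By (35), (36) and Grönwall's lemma,
$$\|\tilde u(t)-u(t)\|_2\lesssim e^{C_*nt}(\delta+e^{-n})\qquad\text{for every }n\ge1 .$$
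Recall that $C_*\le1/(2T)$. If $\delta>0$, choose $n$ with $e^{-n}\sim\delta$. If $\delta=0$, let $n\to\infty$. ∎

**Remark 3** (what is not proved). The results are local in time. The background is Lipschitz, whereas the planar $\log\log$ theorem of [DEL] allows bounded backgrounds and is global. Cores of size $d_0^{-\alpha}$ are not covered: the logarithm in (26) would become a power, and Theorem 1 requires $m'$ to be bounded. We do not know whether such filaments propagate in any class of finite smoothness.
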